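\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}{Question}
\newtheorem{Maintheorem}{Theorem}
\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Multicorrelation sequences on arbitrary groups]{Structure of multicorrelation sequences and multiple recurrence for commuting actions of arbitrary groups}
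\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_1,\dots,T_m$ be commuting measure preserving actions of a countable group $G$, which need not be amenable. We prove that every multicorrelation sequence
$\alpha(g)=\int f_0\cdot (f_1\circ T_1^g)\cdots(f_m\circ T_1^g\cdots T_m^g)\,d\mu$
is the sum of a null function and a function arising from a tower of $m$ isometric extensions. We also prove the multidimensional Szemer\'edi theorem for all groups: the multiple return times of a set $A$ are syndetic, with constants depending only on $m$ and $\mu(A)$. The associated ergodic averages converge along every random walk on $G$, to a limit that does not depend on the walk. These results extend theorems of Leng for $G=\Z$, and of Austin and Zorin-Kranich for amenable $G$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent The ergodic approach to Szemer\'edi's theorem and its multidimensional version \cite{Fu77,FK78} revolves around the \emph{multicorrelation sequences}
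\begin{equation}\label{eq:Z}
\alpha(n)=\int_X f_0\cdot (f_1\circ T_1^n)\cdots(f_m\circ T_m^n)\,d\mu ,
\end{equation}
where $T_1,\dots,T_m$ are commuting invertible measure preserving transformations of a probability space $(X,\mathcal B,\mu)$ and $f_i\in L^\infty(X)$. For powers of a single transformation, Bergelson, Host and Kra \cite{BHK} and Leibman \cite{Leib} found a uniform limit of nilsequences $\phi$ with
\begin{equation}\label{eq:nullZ}
\lim_{N\to\infty}\ \sup_{b\in\Z}\ \frac1N\sum_{n=1}^N|\alpha(n+b)-\phi(n+b)|=0 .
\end{equation}
For commuting transformations, Frantzikinakis \cite{Fr} obtained this up to an arbitrarily small error. His theorem was carried over to the primes in \cite{LMR}, and to integer part polynomial iterates along primes by Koutsogiannis, Le, Moreira and Richter \cite{KLMR}. The problem of removing the error, which is Question~2 in \cite{KLMR}, was solved by Leng \cite{Leng} for the sequences \eqref{eq:Z}. Andreevski and Hern\'andez \cite{AH} then solved it for polynomial iterates of transformations generating a nilpotent group.

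\medskip

When $m=1$, the integers play no special role. By a theorem of Godement \cite{Go}, a matrix coefficient of a unitary representation of \emph{any} group has a canonical mean, and is the sum of an almost periodic function and a function whose absolute value has mean zero. Likewise, the return times of a set of positive measure are syndetic in any group. The aim of this paper is to extend these facts to every $m$.

Let $G$ be a group and let $T_1,\dots,T_m$ be measure preserving $G$-actions on $(X,\mathcal B,\mu)$ that \emph{commute}, meaning that $T_i^gT_j^h=T_j^hT_i^g$ for $i\ne j$ and $g,h\in G$. The standard non-commutative counterpart of \eqref{eq:Z} (see \cite{BMZ,BM}) is
\begin{equation}\label{eq:alpha}
\alpha(g)=\int_X f_0(x)\,f_1(T_1^gx)\,f_2(T_1^gT_2^gx)\cdots f_m(T_1^g\cdots T_m^gx)\,d\mu(x),\qquad g\in G .
\end{equation}
For abelian $G$, replacing $T_i$ by $T_iT_{i-1}^{-1}$ brings \eqref{eq:alpha} back to the shape \eqref{eq:Z}. For $m=2$, Bergelson, McCutcheon and Zhang \cite{BMZ} proved convergence and recurrence when $G$ is amenable. Bergelson and McCutcheon \cite{BM} later used minimal idempotent ultrafilters to prove syndetic recurrence for $m=2$ and every countable $G$. For general $m$ one has the following.

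\begin{theorem}[Zorin-Kranich \cite{ZK}, Austin \cite{Au16}]\label{thm:amenable}
If $G$ is a countable amenable group, then the averages of $\prod_{i=1}^m f_i\circ T_1^g\cdots T_i^g$ along a left F{\o}lner sequence converge in $L^2(X)$. If $f_0=\dots=f_m=1_A$ with $\mu(A)>0$, then the averages of $\alpha$ have a positive limit.
\end{theorem}

The second assertion is due to Austin. For $m\ge3$ and non-amenable $G$, such as a free group, syndetic recurrence has to our knowledge remained open, and no decomposition of $\alpha$ was available.

\medskip

To state our results we need a way of averaging on a countable group $G$. Call a probability measure $\nu$ on $G$ \emph{generating} if its support generates $G$ as a group, and put $\nu_N=\frac1N\sum_{n=1}^N\nu^{*n}$. A bounded function $\psi$ on $G$ is \emph{null} if
\[
\lim_{N\to\infty}\ \sup_{b\in G}\int_G\big(|\psi(gb)|+|\psi(bg)|\big)\,d\nu_N(g)=0\quad\text{for every generating }\nu .
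\]
The choice $G=\Z$, $\nu=\delta_1$ gives the condition in \eqref{eq:nullZ}.

A \emph{flow} is a compact metrizable space on which $G$ acts by homeomorphisms. A factor map $\pi\colon Y\to Y'$ of minimal flows is an \emph{isometric extension} \cite{Fu63} if there is a continuous $G$-invariant function on $\{(y,y'):\pi y=\pi y'\}$ that restricts to a metric on each fiber. A minimal flow has \emph{height at most $m$} if it is obtained from a point by $m$ successive isometric extensions. Such a flow is distal, and height at most $1$ means equicontinuous. For abelian $G$, let $Q(Y)$ be the closure of
\[
\big\{\big((v_0h_0+\dots+v_mh_m)y\big)_{v\in\{0,1\}^{m+1}}:\ y\in Y,\ h_0,\dots,h_m\in G\big\}.
\]
We say that $Y$ has \emph{order $m$} if each coordinate of a point of $Q(Y)$ is determined by the others. Host, Kra and Maass \cite{HKM} showed that the minimal $\Z$-flows of order $m$ are the inverse limits of minimal $m$-step nilsystems.

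\begin{Maintheorem}\label{thm:A}
Let $G$ be a countable group and let $\alpha$ be as in \eqref{eq:alpha}. There are a minimal, uniquely ergodic flow $Y$ of height at most $m$, a point $y\in Y$ and $F\in C(Y)$ such that, with $\phi(g)=F(gy)$, the function $\alpha-\phi$ is null. No other function arising from a distal flow differs from $\alpha$ by a null function. In addition:
\begin{enumerate}
\item[(i)] if $G$ is abelian, then $Y$ can be taken of order $m$;
\item[(ii)] if $G$ has Kazhdan's property $(T)$, then $\phi$ is almost periodic.
\end{enumerate}
\end{Maintheorem}

For $G=\Z$, part (i) recovers Leng's theorem, without using the inverse theorem for the Gowers norms. Our second result is the multidimensional Szemer\'edi theorem for arbitrary groups.

\begin{Maintheorem}\label{thm:B}
Given $m\in\N$ and $\delta>0$, one can find $c>0$ and $K\in\N$ such that the following holds. If $T_1,\dots,T_m$ are commuting measure preserving actions of any group $G$ on a probability space and $\mu(A)\ge\delta$, then $G$ is covered by $K$ left translates, and also by $K$ right translates, of
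\begin{equation}\label{eq:R}
R=\big\{g\in G:\ \mu\big(A\cap (T_1^g)^{-1}A\cap\dots\cap(T_1^g\cdots T_m^g)^{-1}A\big)>c\big\}.
\end{equation}
\end{Maintheorem}

Both results rest on a mean ergodic theorem.

\begin{Maintheorem}\label{thm:C}
Let $T_1,\dots,T_m$ be commuting measure preserving actions of a countable group $G$, and let $f_1,\dots,f_m\in L^\infty(X)$. There is $f^*\in L^2(X)$ such that for every generating $\nu$,
\[
\lim_{N\to\infty}\ \sup_{b\in G}\Big\|\int_G\prod_{i=1}^m f_i\circ T_1^{gb}\cdots T_i^{gb}\,d\nu_N(g)-f^*\Big\|_2=0 .
\]
\end{Maintheorem}

The proofs of Theorems \ref{thm:B} and \ref{thm:C} follow the scheme of Austin \cite{Au10,Au16}. From his work we take sated extensions, co-induction, the non-commutative form of Host's cube construction \cite{Ho}, and the use of Tao's infinitary removal argument \cite{Tao}. We prove the versions we need. The new point is that amenability can be bypassed. The first van der Corput step needs only the approximate stationarity of $\nu_N$, and it leads to multicorrelation sequences of $m-1$ actions. By induction these carry a two-sided invariant mean, even when $\ell^\infty(G)$ has none, and this mean drives all the later steps.

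Theorem \ref{thm:A} uses the two properties singled out in \cite{Fr}: multicorrelation sequences have means, and a van der Corput step lowers $m$. In place of an inverse theorem, we use the second property to attach a Hilbert space norm to $\alpha$. The parallelogram law then produces the isometric extensions.

\begin{remark}
For fixed $N$, the uniform measures on a left F{\o}lner sequence are asymptotically unchanged by left convolution with $\nu_N$. Hence Theorems \ref{thm:B} and \ref{thm:C} contain Theorem \ref{thm:amenable}.
\end{remark}

\begin{remark}
Jamneshan and Pan \cite{JP} proved Theorem \ref{thm:B} for solvable groups, with constants that depend on the derived length. Our constants do not depend on the group, so the theorem also has content for finite $G$. Let $A\subset G^m$ have density at least $\delta$, and consider the $g\in G$ for which $A$ contains more than $c|G|^m$ corners
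\[
(x_1,x_2,\dots,x_m),\ (gx_1,x_2,\dots,x_m),\ \dots,\ (gx_1,gx_2,\dots,gx_m).
\]
Then $K(m,\delta)$ translates of the set of such $g$ cover $G$.
\end{remark}

\section{Proof of main results}

Unless stated otherwise, $G$ is countable, $\nu$ is a generating measure, and functions on probability spaces are real-valued. A \emph{system} is a measure preserving action $T$ of $G^m$ on a standard probability space, or equivalently an $m$-tuple of commuting $G$-actions. Put $V=\{0,\dots,m\}$, and for $i\le j$ in $V$ let
\[
T_{ij}^g=T_{ji}^g=T_{i+1}^g\cdots T_j^g .
\]
Then \eqref{eq:alpha} reads $\alpha(g)=\int\prod_{i\in V}f_i\circ T_{0i}^g\,d\mu$. Let $\cC_m$ be the set of all such functions, over all systems and all $f_i$ with values in $[-1,1]$. Let $\cA_m$ be the uniform closure of the complex linear span of $\cC_m$.

\begin{lemma}\label{lem:class}
The set $\cC_m$ contains $\cC_{m-1}$ and is compact for pointwise convergence. It is closed under products, left and right translations, and the inversion $g\mapsto g^{-1}$.
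\end{lemma}

\begin{proof}
The inclusion is obtained by taking $T_m$ trivial and $f_m=1$. The law of $(f_i(T^\gamma x))_{i\in V,\gamma\in G^m}$ is a probability measure on $[-1,1]^{V\times G^m}$, invariant under right translation of the index $\gamma$. The number $\alpha(g)$ is the integral against this law of a continuous function that depends only on $g$. The invariant measures form a weak$^*$ compact set, so $\cC_m$ is compact. This \emph{symbolic model} also shows that nothing is lost by considering only standard spaces.

Products arise from product systems. Replacing $f_i$ by $f_i\circ T_{0i}^h$ turns $\alpha(g)$ into $\alpha(hg)$. A change of variables gives $\alpha(g^{-1})=\int\prod_i f_i\circ T_{im}^g\,d\mu$, which is \eqref{eq:alpha} for the actions $T_m,\dots,T_1$. Right translations are compositions of the last two operations.
\end{proof}

In particular $\cA_m$ is an algebra. Theorem \ref{thm:C} will be proved by induction on $m$, and the next lemma is the form in which the induction hypothesis is used.

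\begin{lemma}\label{lem:mean}
Suppose that Theorem \ref{thm:C} holds for $m$ actions. There is a positive linear functional $M$ on $\cA_m$ such that, for all $\psi\in\cA_m$ and all generating $\nu$,
\begin{equation}\label{eq:mean}
\int\psi(gb)\,d\nu_N(g)\to M\psi\quad\text{and}\quad\int\psi(bg)\,d\nu_N(g)\to M\psi\quad\text{uniformly in }b .
\end{equation}
It is invariant under left and right translations and under inversion. If some sequence of right translates $\psi(\,\cdot\,b_k)$ tends to $0$ pointwise, then $M\psi=0$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:C} gives the first limit in \eqref{eq:mean}, its independence of $\nu$, and right invariance. The conjugate $\nu'=a\nu a^{-1}$ is generating and $\int\psi(ag)\,d\nu_N=\int\psi(ga)\,d\nu'_N$, which gives left invariance. Using the image of $\nu$ under inversion in the same way gives inversion invariance and the second limit. For the last claim, take $b=b_k$ in the first limit, and let $k\to\infty$ and then $N\to\infty$.
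\end{proof}

We turn to the relevant $\sigma$-algebras. For $\gamma=(\gamma_1,\dots,\gamma_m)\in G^m$ set $\gamma_0=\gamma_{m+1}=1$. For nonempty $e\subset V$ define the subgroup
\[
L_e=\{\gamma\in G^m:\ \gamma_l=\gamma_{l+1}\text{ for all }l\in V\setminus e\}.
\]
Thus $L_{\{i\}}$ is trivial, and $L_{\{i,j\}}$ acts through $T_{ij}$. Let $\cI_e(X)$ be the $\sigma$-algebra of $L_e$-invariant sets, and let
\[
\cJ_e(X)=\bigvee_{j\notin e}\cI_{e\cup\{j\}}(X)\subset\cI_e(X).
\]
We identify functions on a system with their lifts to its extensions. A system $X$ is \emph{sated} if $\E(f\mid\cJ_e(\tilde X))=\E(f\mid\cJ_e(X))$ for every extension $\tilde X$, every $e$ and every $f\in L^2(X)$. The next two lemmas are adapted from \cite{Au16}.

\begin{lemma}\label{lem:sated}
Every system has a sated extension.
\end{lemma}

\begin{proof}
We build extensions $X=X_0\leftarrow X_1\leftarrow\cdots$ and choose a countable dense subset of each $L^2(X_n)$. Arrange that each pair $(f,e)$, with $f$ in one of these sets, is treated at infinitely many stages. When it is treated at stage $n$, choose $X_{n+1}$ so that $\|\E(f\mid\cJ_e(X_{n+1}))\|_2$ is within $2^{-n}$ of its supremum over all extensions of $X_n$.

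Let $X_\infty$ be the inverse limit. An extension $\tilde X$ of $X_\infty$ extends every $X_n$. Hence the conditional expectations of $f$ on $\cJ_e(X_\infty)\subset\cJ_e(\tilde X)$ have the same norm, and so they coincide. The functions $f$ in question are dense in $L^2(X_\infty)$.
\end{proof}

\begin{lemma}\label{lem:coinduce}
Let $X$ be a system, $H\le G^m$ a subgroup, and $\pi\colon Z\to X$ an extension of $H$-actions. There are a system $\tilde X$ and an $H$-equivariant measure preserving map $\tilde X\to Z$ whose composition with $\pi$ is $G^m$-equivariant.
\end{lemma}

\begin{proof}
Disintegrate the measure of $Z$ over $X$ as $\int\zeta_x\,d\mu(x)$. Then $h_*\zeta_x=\zeta_{T^hx}$ almost everywhere, for all $h\in H$. Let
\[
\tilde X=\{z\in Z^{G^m}: z_{h\gamma}=hz_\gamma\text{ for all }h\in H,\ \gamma\in G^m\},
\]
with the action $(\gamma'z)_\gamma=z_{\gamma\gamma'}$. Let $\tilde\mu_x$ be the measure under which the $z_\gamma$, for $\gamma$ in a set of representatives of $H\backslash G^m$, are independent with laws $\zeta_{T^\gamma x}$. It does not depend on the representatives, so $\gamma_*\tilde\mu_x=\tilde\mu_{T^\gamma x}$ and $\int\tilde\mu_x\,d\mu$ is invariant. The map $z\mapsto z_1$ has the required properties.
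\end{proof}

For an action $S$ of $G$ write $\Delta_S^{h,h'}F=(F\circ S^h)(F\circ S^{h'})$. For bounded $F$ define $[F]_\emptyset=\int F\,d\mu$ and, recursively,
\[
[F]_{S_1,\dots,S_k}=\limsup_{N\to\infty}\iint\big[\Delta_{S_1}^{h,h'}F\big]_{S_2,\dots,S_k}\,d\nu_N(h)\,d\nu_N(h').
\]
The operator $F\mapsto\int F\circ S^h\,d\nu(h)$ is a contraction of $L^2$. By strict convexity, its fixed vectors are exactly the $S$-invariant functions. If $\cI(S)$ denotes the invariant $\sigma$-algebra of $S$, von Neumann's theorem therefore gives
\begin{equation}\label{eq:vN}
[F]_S=\|\E(F\mid\cI(S))\|_2^2 .
\end{equation}

To a nonempty $e\subset V$ we attach the following data. List $V\setminus e$ as $j_1,\dots,j_k$, putting first the elements smaller than $\max e$ in increasing order, and then the others in decreasing order. Let $i_s$ be the least element of $e$ exceeding $j_s$, or $\max e$ if there is none. Finally, let $S_s=T_{i_sj_s}$.

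\begin{lemma}\label{lem:vdC}
Suppose that Theorem \ref{thm:C} holds for $m$ actions. Let $i\in e$, let $f$ be $\cI_e$-measurable, and let $f$ and $f_j$, $j\notin e$, be bounded by $1$. Then the function $\beta(g)=\int (f\circ T_{0i}^g)\prod_{j\notin e}f_j\circ T_{0j}^g\,d\mu$ satisfies
\[
(M\beta)^{2^k}\le[f]_{S_1,\dots,S_k}.
\]
\end{lemma}

\begin{proof}
Put $i_{k+1}=\max e$ and $e_s=\{l\in e:l\ge i_s\}$, so that $e_1\supset\dots\supset e_{k+1}$. We prove the following by downward induction on $s$. If $F,F_s,\dots,F_k$ are bounded by $1$ and $F$ is $\cI_{e_s}$-measurable, then
\[
\beta(g)=\int (F\circ T_{0i_s}^g)\prod_{t\ge s}F_t\circ T_{0j_t}^g\,d\mu
\quad\text{satisfies}\quad (M\beta)^{2^{k-s+1}}\le[F]_{S_s,\dots,S_k}.
\]
The case $s=1$ gives the lemma, because $f\circ T_{0i}^g$ does not depend on $i\in e$. For $s=k+1$ both sides equal $\int F\,d\mu$.

Let $s\le k$, write $j=j_s$, and set
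\begin{align*}
u(g)&=(F\circ S_s^g)\prod_{t>s}F_t\circ T_{jj_t}^g,\\
\beta_{h,h'}(g)&=\int\big(\Delta_{S_s}^{h,h'}F\big)\circ T_{0i_s}^g\,\prod_{t>s}\big(\Delta_{T_{jj_t}}^{h,h'}F_t\big)\circ T_{0j_t}^g\,d\mu .
\end{align*}
If $j<i_s$, then also $j<j_t$ for all $t>s$. Changing variables by $T_{0j}^g$ gives
\begin{equation}\label{eq:gram}
\beta(g)=\langle F_s,u(g)\rangle,\qquad \beta_{h,h'}(g)=\langle u(hg),u(h'g)\rangle .
\end{equation}
By Cauchy--Schwarz, $\big(\int\beta(hg)\,d\nu_N(h)\big)^2\le\iint\beta_{h,h'}(g)\,d\nu_N(h)\,d\nu_N(h')$ for all $g$ and $N$. All functions of $g$ here belong to $\cA_m$. As $M$ is positive and left invariant, we obtain
\begin{equation}\label{eq:step}
(M\beta)^2\le\iint M\beta_{h,h'}\,d\nu_N(h)\,d\nu_N(h').
\end{equation}
If instead $j>i_s$, then $j>j_t$ for all $t>s$. Since $T_{0l}^g=T_{lj}^{g^{-1}}T_{0j}^g$ for $l\le j$, the identities \eqref{eq:gram} now hold with $\beta(g^{-1})$ and $\beta_{h,h'}(g^{-1})$ on the left. Inversion invariance of $M$ again gives \eqref{eq:step}.

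The action $S_s$ commutes with $L_{e_s}$. Indeed, in the first case they involve disjoint sets of coordinates of $G^m$, and in the second case $L_{e_s}$ is trivial. So $\Delta_{S_s}^{h,h'}F$ is $\cI_{e_s}$-measurable, and $i_s$ may be replaced by $i_{s+1}$ in the definition of $\beta_{h,h'}$. Thus the induction hypothesis applies to $\beta_{h,h'}$. To finish, raise \eqref{eq:step} to the power $2^{k-s}$, apply Jensen's inequality, and let $N\to\infty$.
\end{proof}

The next lemma does not depend on Theorem \ref{thm:C}.

\begin{lemma}\label{lem:magic}
Let $X$ be sated and let $f$ be bounded and $\cI_e$-measurable. If $\E(f\mid\cJ_e)=0$, then $[f]_{S_1,\dots,S_k}=0$.
\end{lemma}

\begin{proof}
Let $1\le s\le k$, and let $F$ be a bounded $\cI_e$-measurable function on any system $X'$. We claim that on some extension of $X'$ there is a bounded $\cI_{e\cup\{j_s\}}$-measurable function $D_s$ with
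\begin{equation}\label{eq:peel}
[F]_{S_1,\dots,S_s}=[FD_s]_{S_1,\dots,S_{s-1}} .
\end{equation}
As $FD_s$ is again $\cI_e$-measurable, the claim can be applied for $s=k,\dots,1$ in turn. This gives $[f]_{S_1,\dots,S_k}=\int fD_1\cdots D_k$ on an extension $\tilde X$ of $X$. The product $D_1\cdots D_k$ is $\cJ_e(\tilde X)$-measurable, so the integral vanishes by satedness.

To prove the claim, write $i=i_s$ and $j=j_s$. Let $W$ be $V$ with the integers strictly between $i$ and $j$ removed. Our ordering ensures that $W\supset e\cup\{j_1,\dots,j_s\}$. Put $H=L_W$ and $L=L_{\{i,j\}}$. An element of $G^m$ lies in $H$ exactly when it is constant on the block of coordinates $\min(i,j)<l\le\max(i,j)$. The group $L$ is the direct factor of $H$ corresponding to this block, so it is normal in $H$.

Exactly one of the coordinates $j$ and $j+1$ lies in the block. Hence each coset $\gamma L\subset H$ contains exactly one element $\theta(\gamma)$ of $L_{W\setminus\{j\}}$. The map $\theta$ is a homomorphism and is the identity on $L_{W\setminus\{j\}}$. It maps $L_{e\cup\{j\}}$ into $L_{e\cup\{j\}}\cap L_{W\setminus\{j\}}=L_e$.

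Let $Z=X'\times X'$ carry the relatively independent product measure over $\cI_{\{i,j\}}$. This measure is invariant under $\mathrm{id}\times T^\gamma$ for $\gamma\in L$. By normality it is also invariant under $T^\gamma\times T^\gamma$ for $\gamma\in H$. Therefore $\gamma\mapsto T^\gamma\times T^{\theta(\gamma)}$ is a measure preserving action of $H$ on $Z$, which extends $X'$ through the first coordinate.

The function $D_s(x,x')=F(x')$ is $L_{e\cup\{j\}}$-invariant. For $t<s$ we have $\{i_t,j_t\}\subset W\setminus\{j\}$, so $S_t$ acts diagonally on $Z$ and
\[
\Delta_{S_t}^{h,h'}(F'\otimes F')=\Delta_{S_t}^{h,h'}F'\otimes\Delta_{S_t}^{h,h'}F'
\]
for every bounded $F'$ on $X'$. Also $[F']_{S_s}=\int_Z F'\otimes F'$ by \eqref{eq:vN}. Unwinding the recursion yields $[F]_{S_1,\dots,S_s}=[F\otimes F]_{S_1,\dots,S_{s-1}}$, which is \eqref{eq:peel} on $Z$. The right-hand side and the invariance of $D_s$ involve only subgroups of $H$. They therefore persist in the $G^m$-extension given by Lemma \ref{lem:coinduce}.
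\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The case $m=0$ is trivial, so assume the theorem for $m-1$ actions. By Lemma \ref{lem:sated} and linearity, we may assume that $X$ is sated and that the $f_i$ take values in $[-1,1]$. Put $u(g)=\prod_{i=1}^mf_i\circ T_{0i}^g$ and $e=\{m\}$, so that $k=m$ and $S_s=T_{s-1,m}$. It is enough to treat two cases.

Suppose first that $f_m$ is $\cJ_e$-measurable. By approximation in $L^2$ and linearity, we may take $f_m=D_0\cdots D_{m-1}$ with $D_j$ bounded and $T_{jm}$-invariant. Then $u(g)=D_0\prod_{j=1}^{m-1}(f_jD_j)\circ T_{0j}^g$, and the induction hypothesis applies.

Suppose now that $\E(f_m\mid\cJ_e)=0$. We show that $f^*=0$ works. Fix $\nu$ and put $\ell=\limsup_N\sup_b\|\int u(gb)\,d\nu_N(g)\|_2$. The functions
\begin{equation}\label{eq:lower}
\beta_{h,h'}(g)=\langle u(hg),u(h'g)\rangle=\int\prod_{i=1}^m\big(\Delta_{T_{0i}}^{h,h'}f_i\big)\circ T_{1i}^g\,d\mu
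\end{equation}
lie in $\cC_{m-1}$. For fixed $N'$ we have $\|\nu_{N'}*\nu_N-\nu_N\|_{\ell^1}\le2N'/N$. By Cauchy--Schwarz and Lemma \ref{lem:mean} for $m-1$,
\[
\ell^2\le\limsup_{N\to\infty}\,\sup_b\int\Big\|\int u(hgb)\,d\nu_{N'}(h)\Big\|_2^2\,d\nu_N(g)=\iint M\beta_{h,h'}\,d\nu_{N'}(h)\,d\nu_{N'}(h').
\]
Lemma \ref{lem:vdC} for the actions $T_2,\dots,T_m$ gives $(M\beta_{h,h'})^{2^{m-1}}\le[\Delta_{S_1}^{h,h'}f_m]_{S_2,\dots,S_m}$. Using Jensen's inequality and letting $N'\to\infty$, we get $\ell^{2^m}\le[f_m]_{S_1,\dots,S_m}$. This vanishes by Lemma \ref{lem:magic}.
\end{proof}

From now on Lemmas \ref{lem:mean} and \ref{lem:vdC} hold for all $m$ and all countable groups. The following is the qualitative form of Theorem \ref{thm:B}.

\begin{theorem}\label{thm:positive}
If $\mu(A)>0$, then $\alpha(g)=\mu\big(\bigcap_{i\in V}(T_{0i}^g)^{-1}A\big)$ satisfies $M\alpha>0$.
\end{theorem}

\begin{proof}
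We may assume that $X$ is sated and that the underlying Borel space is compact metric. The measures $\int(T_{00}^g,\dots,T_{0m}^g)_*\mu\,d\nu_N(g)$ on $X^V$ converge weakly to a measure $\lambda$. All their marginals equal $\mu$. So, by approximation, $\int\prod_if_i(x_i)\,d\lambda$ is the mean of \eqref{eq:alpha} for all bounded measurable $f_i$. For bounded $\cI_e$-measurable $f$ we have:
\begin{enumerate}
\item[(a)] $f(x_i)=f(x_j)$ holds $\lambda$-almost everywhere for $i,j\in e$;
\item[(b)] $\int f(x_i)\,\Phi\,d\lambda=\int\E(f\mid\cJ_e)(x_i)\,\Phi\,d\lambda$ if $i\in e$ and $\Phi$ is a bounded function of $(x_j)_{j\notin e}$.
\end{enumerate}
Property (a) is immediate. For (b) it suffices to consider product functions $\Phi$, and to apply Lemmas \ref{lem:vdC} and \ref{lem:magic} to $f-\E(f\mid\cJ_e)$.

Let $\cU$ be a nonempty family of nonempty subsets of $V$ that is closed under taking supersets. Put $\cI_{\cU,i}=\bigvee_{e\in\cU,\,e\ni i}\cI_e$. We show by induction on $|\cU|$ that, for $A_i\in\cI_{\cU,i}$,
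\begin{equation}\label{eq:removal}
\lambda(A_0\times\dots\times A_m)=0\quad\Longrightarrow\quad\mu(A_0\cap\dots\cap A_m)=0 .
\end{equation}
The theorem is the case where $\cU$ consists of all nonempty subsets. For $\cU=\{V\}$, \eqref{eq:removal} follows from (a).

Otherwise let $e$ be a minimal member of $\cU$, and let $\cU'=\cU\setminus\{e\}$. Note that $\cJ_e\subset\cI_{\cU',i}$ for $i\in e$. Let $\cF$ be the $\sigma$-algebra $\bigotimes_{i\in V}\cI_{\cU',i}$ on $X^V$. Every member of $\cU'$ contains an index outside $e$. So by (a), property (b) applies to all bounded $\cF$-measurable $\Phi$.

Let $\cP\subset\cI_e$ be a finite algebra, and let $\hat\cP$ be its pullback to $X^V$ through any coordinate in $e$. We claim that for $i\in e$ and bounded $\cI_{\cU,i}$-measurable $f$,
\begin{equation}\label{eq:cond}
\E_\lambda\big(f(x_i)\mid\hat\cP\vee\cF\big)=\E_\mu\big(f\mid\cP\vee\cI_{\cU',i}\big)(x_i).
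\end{equation}
It suffices to treat $f=ab$ with $a$ and $b$ bounded and measurable for $\cI_e$ and $\cI_{\cU',i}$ respectively. Put $a'=a-\E(a\mid\cP\vee\cJ_e)$. Then $\E(a'1_P\mid\cJ_e)=0$ for all $P\in\cP$, so by (b) the function $a'(x_i)$ is orthogonal to $L^2(\hat\cP\vee\cF)$. The left side of \eqref{eq:cond} therefore equals $\big(b\,\E(a\mid\cP\vee\cJ_e)\big)(x_i)$. This is a $\cP\vee\cI_{\cU',i}$-measurable function of $x_i$, which proves the claim.

Now assume $\lambda(\prod_iA_i)=0$, and let $\epsilon=1/(m+2)$. Put
\[
B_i=\big\{\E(1_{A_i}\mid\cP\vee\cI_{\cU',i})>1-\epsilon\big\}\ \text{ for }i\in e,\qquad B_i=A_i\ \text{ for }i\notin e .
\]
The set $B=\prod_iB_i$ belongs to $\hat\cP\vee\cF$. By \eqref{eq:cond}, $\lambda(B\cap\{x_i\notin A_i\})\le\epsilon\lambda(B)$ for every $i$. Summing over $i$ gives $\lambda(B)\le(m+1)\epsilon\lambda(B)$, so $\lambda(B)=0$.

Let $P$ be an atom of $\cP$. For $l\in e$ write $B_l\cap P=C_l\cap P$ with $C_l\in\cI_{\cU',l}$, and for $l\notin e$ let $C_l=A_l$. Fix $i\in e$. By (a) and (b),
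\[
\int_{\prod_lC_l}\E(1_P\mid\cJ_e)(x_i)\,d\lambda=\lambda\big(B\cap\{x_i\in P\}\big)=0 .
\]
So $\prod_lC_l$ becomes $\lambda$-null when $C_i$ is intersected with $P'=\{\E(1_P\mid\cJ_e)>0\}\in\cI_{\cU',i}$. By induction, $\mu(P'\cap\bigcap_lC_l)=0$. Since $P\subset P'$ up to a null set, we get $\mu(P\cap\bigcap_lB_l)=0$, and hence $\mu(\bigcap_lB_l)=0$.

Finally let $\cP$ increase to $\cI_e$. Martingale convergence gives $\mu(B_l\triangle A_l)\to0$ for each $l$, and \eqref{eq:removal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The set $R^{-1}$ is the set \eqref{eq:R} for the actions $T_m,\dots,T_1$, so we need only consider left translates. Suppose that the statement fails for some $m$ and $\delta$. For each $n$ there are then a group $G_n$, commuting actions of it, and a set of measure at least $\delta$, whose multicorrelation sequence $\alpha_n$ has the following property. Whenever $E\subset G_n$ and $|E|\le n$, some $b\in G_n$ satisfies $\alpha_n\le1/n$ on $Eb$.

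Let $\mathbb F$ be the free group on $b_1,b_2,\dots$. Let $E_k$ be the finite set of words of length at most $k$ in $b_1^{\pm1},\dots,b_{k-1}^{\pm1}$. Choosing the images of the generators one after another, we obtain homomorphisms $\tau_n\colon\mathbb F\to G_n$ such that $\alpha_n\circ\tau_n\le1/n$ on $E_kb_k$ whenever $|E_k|\le n$.

Pull the actions back to $\mathbb F$, pass to their symbolic models on $\{0,1\}^{\mathbb F^m}$, and take a weak$^*$ limit along a subsequence. We obtain commuting $\mathbb F$-actions and a set of measure at least $\delta$ whose multicorrelation sequence $\alpha$ vanishes on every $E_kb_k$. Thus $\alpha(\,\cdot\,b_k)\to0$ pointwise, and $M\alpha=0$ by Lemma \ref{lem:mean}. This contradicts Theorem \ref{thm:positive}.
\end{proof}

It remains to prove the structure theorem. Call a continuous function $F$ on a flow $Y$ an \emph{$m$-coordinate} if $g\mapsto F(gy)$ lies in $\cC_m$ for every $y\in Y$. Call $Y$ \emph{$m$-admissible} if its $m$-coordinates separate points. This property passes to subflows and to countable products. By Lemma \ref{lem:class}, $\cC_m$ itself is an $m$-admissible flow under $(g\psi)(h)=\psi(hg)$, with the evaluations as coordinates.

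\begin{lemma}\label{lem:tower}
Every minimal $m$-admissible flow is a factor of a minimal $m$-admissible flow of height at most $m$.
\end{lemma}

\begin{proof}
A minimal $0$-admissible flow is a point. Let $m\ge1$ and argue by induction. Let $\mathcal K$ be the set of positive semidefinite kernels $\kappa\colon G\times G\to[-1,1]$ such that $g\mapsto\kappa(hg,h'g)$ lies in $\cC_{m-1}$ for all $h,h'$. With pointwise convergence and the action $(g\kappa)(h,h')=\kappa(hg,h'g)$, this is an $(m-1)$-admissible flow. For $\kappa\in\mathcal K$ and $a\colon G\to\mathbb R$ put
\[
\|a\|_\kappa^2=\sup_c\Big(2\sum_hc(h)a(h)-\sum_{h,h'}c(h)c(h')\kappa(h,h')\Big),
\]
where $c$ ranges over the finitely supported real functions on $G$. This is the norm of the reproducing kernel Hilbert space of $\kappa$, and it is infinite outside that space. The function $(\kappa,a)\mapsto\|a\|_\kappa^2$ is $G$-invariant. It is also lower semicontinuous, being a supremum of continuous functions. Hence
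\[
\Omega=\{(\kappa,a)\in\mathcal K\times\cC_m:\ \|a\|_\kappa\le1\}
\]
is an $m$-admissible flow.

This flow projects onto $\cC_m$. Indeed, any $a\in\cC_m$ has the form $a(g)=\langle f_0,u(g)\rangle$, with $u$ as in the proof of Theorem \ref{thm:C}. The kernel $\kappa(h,h')=\langle u(h),u(h')\rangle$ lies in $\mathcal K$ by \eqref{eq:lower}, and $\|a\|_\kappa\le\|f_0\|_2\le1$.

Let $Y$ be minimal and $m$-admissible. A countable separating family of coordinates embeds $Y$ in $\cC_m^{\N}$. Choose a minimal subflow $\tilde Y\subset\Omega^{\N}$ that projects onto $Y$, and let $Y'$ be its image in $\mathcal K^{\N}$. We show that $\tilde Y\to Y'$ is isometric.

An invariant lower semicontinuous function on a minimal flow is constant, because its sublevel sets are closed and invariant. So there are constants $r_n$ with $\|a_n\|_{\kappa_n}=r_n$ for all $(\kappa_n,a_n)_n\in\tilde Y$. If $(\kappa_n,a_n)_n$ and $(\kappa_n,a_n')_n$ lie in the same fiber, the parallelogram law gives
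\[
\|a_n-a_n'\|_{\kappa_n}^2+\|a_n+a_n'\|_{\kappa_n}^2=4r_n^2 .
\]
Both summands are lower semicontinuous functions of the pair of points, and their sum is constant. So both are continuous. Therefore $\sum_n2^{-n}\|a_n-a_n'\|_{\kappa_n}$ is a continuous invariant metric on the fibers.

By induction, $Y'$ is a factor of a minimal $(m-1)$-admissible flow $Y''$ of height at most $m-1$. Take a minimal subflow of the fiber product $\tilde Y\times_{Y'}Y''$. It is $m$-admissible, it has $Y$ as a factor, and the same metric makes it an isometric extension of $Y''$.
\end{proof}

\begin{lemma}\label{lem:rigid}
\leavevmode
\begin{enumerate}
\item[(a)] Every orbit closure in an $m$-admissible flow is uniquely ergodic.
\item[(b)] Let $\pi\colon W\to Z$ be a factor map of minimal distal flows, with $W$ uniquely ergodic. If $F\in C(W)$ agrees almost everywhere with a measurable function of $\pi$, then $F=F'\circ\pi$ for some $F'\in C(Z)$.
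\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $W$ be the orbit closure of $w$. By the Stone--Weierstrass theorem, $\psi_F(g)=F(gw)$ lies in $\cA_m$ for every $F\in C(W)$. The functional $F\mapsto M\psi_F$ defines an invariant measure. By \eqref{eq:mean}, $\int F(g\,\cdot\,)\,d\nu_N(g)\to M\psi_F$ uniformly on $W$, so there is no other.

(b) A distal extension of minimal flows has a relatively invariant measure \cite{Gl}. This is a continuous equivariant map $z\mapsto\eta_z$, where $\eta_z$ is a probability measure on $\pi^{-1}(z)$. If $\eta$ is the invariant measure of $W$, uniqueness gives $\eta=\int\eta_z\,d(\pi_*\eta)(z)$. So $F'(z)=\int F\,d\eta_z$ is a continuous version of $\E(F\mid Z)$, and $F=F'\circ\pi$ almost everywhere. Since $\eta$ has full support, equality holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We use two classical facts \cite{Aus}: orbit closures in distal flows are minimal, and every point of a flow is proximal to a point with minimal orbit closure.

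Write $\alpha=\sum_{l=1}^rz_l\alpha_l$ with $z_l\in\mathbb C$ and $\alpha_l\in\cC_m$. In the flow $\cC_m^r$, the point $(\alpha_l)_l$ is proximal to a point $(\phi_l)_l$ with minimal orbit closure. Put $\phi=\sum_lz_l\phi_l$. Then $|\alpha-\phi|^2\in\cA_m$, and by proximality a sequence of its right translates tends to $0$ pointwise. Lemma \ref{lem:mean} gives $M|\alpha-\phi|^2=0$, so $\alpha-\phi$ is null by \eqref{eq:mean}. By Lemma \ref{lem:tower}, $\phi$ arises from a minimal $m$-admissible flow $Y$ of height at most $m$. By Lemma \ref{lem:rigid}(a), $Y$ has a unique invariant measure $\eta$.

Suppose that $\phi'\ne\phi$ also arises from a distal flow. Then $\psi=\phi-\phi'$ arises from a minimal flow. So there are $\epsilon>0$ and a finite $E\subset G$ with $\sum_{h\in E}|\psi(hg)|\ge\epsilon$ for all $g$. For $\nu$ of full support this gives $\int|\psi|\,d\nu_N\ge\epsilon\min_{h\in E}\nu(h)$, so $\psi$ is not null. This proves uniqueness.

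\smallskip
(i) Let $G$ be abelian and $Q=Q(Y)$. We adapt the dual function argument of Host and Kra \cite{HK}. Let $(g,h)\in G\times G^{m+1}$ act on the $v$-th coordinate of $Q$ by $g+v\cdot h$. Then $Q$ is the orbit closure of any diagonal point. It is distal, hence minimal. Composition with a homomorphism preserves the form \eqref{eq:alpha}. So $Q$ is $m$-admissible both for this group and for the subgroup $\{0\}\times G^{m+1}$, which fixes the coordinate $y_0$.

Let $\eta_Q$ be the invariant measure of $Q$. For $y\in Y$, let $\eta_y$ be the unique $G^{m+1}$-invariant measure on the $G^{m+1}$-orbit closure of $(y,\dots,y)$. The map $y\mapsto\eta_y$ is equivariant, and it is Borel because it is a limit of F{\o}lner averages. By uniqueness, $\eta_Q=\int\eta_y\,d\eta(y)$.

Let $\cZ$ be the $\sigma$-algebra of Borel sets $B\subset Y$ for which $1_B(y_0)$ agrees $\eta_Q$-almost everywhere with a function of $(y_v)_{v\ne0}$. Let $f$ be bounded and Borel on $Y$. Each $\eta_y$ is ergodic, so the $G^{m+1}$-averages of $\prod_{v\ne0}f(y_v)$ converge in $L^2(\eta_Q)$ to $D(y_0)$, where $D(y)=\int\prod_{v\ne0}f(y_v)\,d\eta_y$. These averages do not involve $y_0$, so $D$ is $\cZ$-measurable. Hence
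\begin{equation}\label{eq:dual}
\int_Q\prod_vf(y_v)\,d\eta_Q=\int_YfD\,d\eta=0\qquad\text{if }\E(f\mid\cZ)=0 .
\end{equation}

Now let $F$ be an $m$-coordinate of $Y$. For fixed $y$, write $F(gy)$ in the form \eqref{eq:alpha} with $g=t_0+\dots+t_m$. Change variables by $T^\gamma$, where $\gamma_l=-(t_l+\dots+t_m)$. The $i$-th factor of the integrand then no longer depends on $t_i$. So for finite $\Phi\subset G$, applying Cauchy--Schwarz $m+1$ times gives
\[
\Big|\E_{t\in\Phi^{m+1}}(fF)\big((t_0+\dots+t_m)y\big)\Big|^{2^{m+1}}\le\E_{t^0,t^1\in\Phi^{m+1}}\prod_vf\big((t_0^{v_0}+\dots+t_m^{v_m})y\big).
\]
Integrating over $y$ and using Jensen's inequality, we obtain
\[
\Big|\int fF\,d\eta\Big|^{2^{m+1}}\le\E_{t^0,t^1\in\Phi^{m+1}}\int\prod_vf\big((v\cdot(t^1-t^0))y\big)\,d\eta(y).
\]
Let $\Phi$ run through a F{\o}lner sequence. The measures on $Q$ defined by the right side are asymptotically invariant, so they converge weakly to $\eta_Q$. All their marginals equal $\eta$, so the right side tends to $\int\prod_vf(y_v)\,d\eta_Q$.

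Take $f=F-\E(F\mid\cZ)$. By \eqref{eq:dual} we get $\int f^2\,d\eta=\int fF\,d\eta=0$. Thus $F(y_0)$ is almost everywhere a function of $(y_v)_{v\ne0}$. By Lemma \ref{lem:rigid}(b), applied to the projection that forgets $y_0$, this holds everywhere on $Q$. The $m$-coordinates separate points, so $y_0$ is determined by the other coordinates. The reflections of the cube preserve $Q$, so the same is true of every $y_v$.

\smallskip
(ii) The action on $(Y,\eta)$ is ergodic, and it is measure distal because $Y$ is a tower of isometric extensions. By a theorem of Chifan and Peterson, proved also by Ibarluc\'ia and Tsankov \cite{IT}, an ergodic distal action of a group with property $(T)$ has discrete spectrum. So the closure $C$ of the image of $G$ in the unitary group of $L^2(\eta)$ is a compact group. Let $\tau\colon G\to C$ be the natural homomorphism.

The flow $C$ is $1$-admissible, since convolutions separate its points. Hence the orbit closure $W$ of $(y,1)$ in $Y\times C$ is distal, minimal and uniquely ergodic. Suppose that a measurable $\xi\colon Y\to\mathbb C^n$ satisfies $\xi(gy')=\sigma(\tau(g))\xi(y')$ for a unitary representation $\sigma$ of $C$. Then $(y',t)\mapsto\sigma(t)^{-1}\xi(y')$ is invariant on $W$, hence almost everywhere constant. So $\xi(y')$ is almost everywhere a function of $t$. The components of such maps $\xi$ span $L^2(\eta)$, so the same holds for $F(y')$, where $\phi(g)=F(gy)$. By Lemma \ref{lem:rigid}(b), $\phi=F'\circ\tau$ with $F'$ continuous on $C$. Thus $\phi$ is almost periodic.
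\end{proof}

The last example shows that part (ii) fails for free groups, and that $\phi$ need not factor through the abelianization of $G$ even when it has no almost periodic part.

\begin{example}
Let $H$ be the discrete Heisenberg group, with integer coordinates $p,q,r$, where $p$ and $q$ are homomorphisms and $r(gh)=r(g)+r(h)+p(g)q(h)$. Fix an irrational $\theta$ and put $\chi(n)=e^{2\pi i\theta n}$. Let $X$ be the set of triples of circle-valued functions on $H^2$ such that
\[
w_0(a,b)\,w_1(ga,b)\,w_2(ga,gb)=\chi(r(g))\qquad\text{for all }a,b,g\in H .
\]
It is nonempty: take $w_0=\chi(p(a)q(b)-r(b))$, $w_1=\chi(-p(a)q(b))$ and $w_2=\chi(r(b))$. It is compact and invariant under right translations by the amenable group $H^2$, so it carries an invariant measure. The functions $f_i(w)=w_i(1,1)$ give $\alpha(g)=\chi(r(g))$.

The right translates of $\alpha$ are constant multiples of the functions $\chi(r(g))e^{2\pi itp(g)}$, on which $H$ acts as a circle extension of a rotation. So $\phi=\alpha$. This function is orthogonal to all almost periodic functions, because the center of $H$ acts with finite order in every finite-dimensional unitary representation. Pulling back along a surjection onto $H$ gives the same example on the free group of rank two.
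\end{example}

\section{Open questions}

Three problems are left untouched by our methods. For abelian $G$, the set of multiple return times meets every IP set \cite{FK85}. For $m=2$ and arbitrary $G$, it meets every central set \cite{BM}. Our argument gives syndeticity but neither of these properties.

\begin{question}
Let $m\ge3$. For small enough $c>0$, does the set $R$ in \eqref{eq:R} meet every central subset of $G$? Does it meet every IP set?
\end{question}

The proof of Theorem \ref{thm:A}(i) uses the fact that the cubes in an abelian group form a group. The conclusion has a natural analogue without commutativity.

\begin{question}
Can the flow $Y$ in Theorem \ref{thm:A} always be chosen so that, in the closure of
\[
\big\{(h_0^{v_0}\cdots h_m^{v_m}y)_{v\in\{0,1\}^{m+1}}:\ y\in Y,\ h_0,\dots,h_m\in G\big\},
\]
each coordinate of a point is determined by the others?
\end{question}

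Finally, the constants in Theorem \ref{thm:B} come from a compactness argument.

\begin{question}
What explicit bounds can be given for $c(m,\delta)$ and $K(m,\delta)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AH} J.~Andreevski and F.~Hern\'andez, On the structure of polynomial multicorrelation sequences arising from nilpotent actions, arXiv:2610.22076.

\bibitem{Aus} J.~Auslander, \emph{Minimal flows and their extensions}, North-Holland, 1988.

\bibitem{Au10} T.~Austin, Deducing the multidimensional Szemer\'edi theorem from an infinitary removal lemma, \emph{J. Anal. Math.} 111 (2010).

\bibitem{Au16} T.~Austin, Non-conventional ergodic averages for several commuting actions of amenable groups, \emph{J. Anal. Math.} 130 (2016).

\bibitem{BHK} V.~Bergelson, B.~Host and B.~Kra, Multiple recurrence and nilsequences, \emph{Invent. Math.} 160 (2005).

\bibitem{BM} V.~Bergelson and R.~McCutcheon, Central sets and a non-commutative Roth theorem, \emph{Amer. J. Math.} 129 (2007).

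\bibitem{BMZ} V.~Bergelson, R.~McCutcheon and Q.~Zhang, A Roth theorem for amenable groups, \emph{Amer. J. Math.} 119 (1997).

\bibitem{Fr} N.~Frantzikinakis, Multiple correlation sequences and nilsequences, \emph{Invent. Math.} 202 (2015).

\bibitem{Fu63} H.~Furstenberg, The structure of distal flows, \emph{Amer. J. Math.} 85 (1963).

\bibitem{Fu77} H.~Furstenberg, Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions, \emph{J. Anal. Math.} 31 (1977).

\bibitem{FK78} H.~Furstenberg and Y.~Katznelson, An ergodic Szemer\'edi theorem for commuting transformations, \emph{J. Anal. Math.} 34 (1978).

\bibitem{FK85} H.~Furstenberg and Y.~Katznelson, An ergodic Szemer\'edi theorem for IP-systems and combinatorial theory, \emph{J. Anal. Math.} 45 (1985).

\bibitem{Gl} S.~Glasner, Relatively invariant measures, \emph{Pacific J. Math.} 58 (1975).

\bibitem{Go} R.~Godement, Les fonctions de type positif et la th\'eorie des groupes, \emph{Trans. Amer. Math. Soc.} 63 (1948).

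\bibitem{Ho} B.~Host, Ergodic seminorms for commuting transformations and applications, \emph{Studia Math.} 195 (2009).

\bibitem{HK} B.~Host and B.~Kra, Nonconventional ergodic averages and nilmanifolds, \emph{Ann. of Math.} 161 (2005).

\bibitem{HKM} B.~Host, B.~Kra and A.~Maass, Nilsequences and a structure theorem for topological dynamical systems, \emph{Adv. Math.} 224 (2010).

\bibitem{IT} T.~Ibarluc\'ia and T.~Tsankov, A model-theoretic approach to rigidity of strongly ergodic, distal actions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{JP} A.~Jamneshan and M.~Pan, Uniform syndeticity in multiple recurrence, \emph{Ergodic Theory Dynam. Systems} 45 (2025).

\bibitem{KLMR} A.~Koutsogiannis, A.~N.~Le, J.~Moreira and F.~K.~Richter, Structure of multicorrelation sequences with integer part polynomial iterates along primes, arXiv:2004.11835.

\bibitem{LMR} A.~N.~Le, J.~Moreira and F.~K.~Richter, A decomposition of multicorrelation sequences for commuting transformations along primes, arXiv:2001.11523.

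\bibitem{Leib} A.~Leibman, Nilsequences, null-sequences, and multiple correlation sequences, \emph{Ergodic Theory Dynam. Systems} 35 (2015).

\bibitem{Leng} J.~Leng, Structured extensions and multi-correlation sequences, arXiv:2504.07038.

\bibitem{Tao} T.~Tao, A correspondence principle between (hyper)graph theory and probability theory, and the (hyper)graph removal lemma, \emph{J. Anal. Math.} 103 (2007).

\bibitem{ZK} P.~Zorin-Kranich, Norm convergence of multiple ergodic averages on amenable groups, \emph{J. Anal. Math.} 130 (2016).

\end{thebibliography}
\end{document}
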